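# K-moduli of Fano varieties in positive and mixed characteristic

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that the K-moduli theorem for Fano varieties is false in every positive characteristic and over the integers. For each prime $p$ we construct a strictly K-semistable Fano variety of characteristic $p$ which has no K-polystable degeneration. It follows that the stack of K-semistable Fano varieties has no good or adequate moduli space.

We also construct K-stable Fano varieties, over $\overline{\mathbb F}_p((t))$ and over number fields, which acquire no semi-log canonical Fano reduction in characteristic $p$ after any base change. The examples are built from quotients of weighted hypersurfaces by $\mathbb Z/p$. The proofs do not assume resolution of singularities, the minimal model programme or inversion of adjunction.

# 1. Introduction

## 1.1 Introduction

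A family of Fano varieties over a punctured curve usually has many Fano limits. In characteristic zero, K-stability singles out the right ones. After a base change, a family of K-semistable Fano varieties has a K-semistable limit, and this limit degenerates to a unique K-polystable Fano variety. These facts underlie the construction of the projective K-moduli spaces.

The definition of K-stability makes sense over any field. It is therefore natural to ask whether K-moduli spaces exist in characteristic $p$, or over $\mathbb Z$. The question appears in the list of open problems of Xu and Zhuang [23, Section 2], who point to the lack of resolution of singularities and of the minimal model programme as the main obstacle. We show that, for every $p$, the statement itself fails.

Sections 2 and 3 contain preliminary material on valuations and K-stability. In Section 4 we construct K-stable Fano varieties with wild quotient singularities. We use them in Section 5 to rule out a moduli space, and in Section 6 to disprove K-semistable reduction. An elementary dimension count is left to the Appendix.

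## 1.2 Background

### 1.2.1 The K-moduli theorem

Let $\mathfrak M_{n,V}$ be the stack of flat projective families $\mathcal X\to S$ of K-semistable Fano varieties of dimension $n$ and volume $V$. We require $\omega^{[m]}_{\mathcal X/S}$ to be invertible and to commute with base change for sufficiently divisible $m$.

**Theorem 1.1** ([3, 4, 5, 16]; see [23, Theorem 4] for full attributions). *In characteristic zero, $\mathfrak M_{n,V}$ is an algebraic stack of finite type with a projective good moduli space.*

Two ingredients concern us. Li and Xu proved Tian's conjecture that K-stability of a Fano variety can be tested on *special* test configurations, meaning those whose central fibre is a Fano variety [15]. They also proved that a family of Fano varieties has a Fano limit after base change. Li, Wang and Xu proved that a K-semistable Fano variety has a unique K-polystable special degeneration [14].

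### 1.2.2 Non-normal limits in positive characteristic

Rings of modular invariants can have small depth [8]. Klt singularities of characteristic $p$ need not be Cohen–Macaulay [22, 24], and plt centres need not be normal [7].

The work closest to ours is that of Kollár [12], who showed that flat families of stable threefold pairs do not form a proper moduli theory in any positive characteristic. In his examples the natural limit fails Serre's condition $S_2$. Posva constructed further locally stable families of this kind from $\alpha_p$-quotients [19]. The idea of obstructing properness by such a limit is Kollár's. So is the use of a nonsplit extension which splits on a cover of degree $p$, which reappears in Section 5. Test configurations which split an extension go back to Ross and Thomas [21]. We know of no earlier counterexample to the K-moduli theorem.

### 1.2.3 Uniqueness of limits

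A bad limit disproves properness only if every other limit is excluded. The uniqueness theorems for Fano limits [5, 17] apply inversion of adjunction to the competing family, over whose singularities we have no control. We instead construct a valuation of negative log discrepancy directly on the competing special fibre. The main tool is a quantitative form of Abhyankar's theorem that exceptional divisors over regular schemes are ruled [1].

## 1.3 Notation and conventions

- $p$ is a prime, and $G$ is a cyclic group of order $p$ with generator $\sigma$.
- $k$ is an algebraically closed field.
- A *Fano variety* is a normal projective klt variety with ample anticanonical divisor. Over a nonclosed field, all conditions refer to the algebraic closure.
- The integer $m$ is positive and sufficiently divisible.
- A *divisorial valuation* is one of the form $c\operatorname{ord}_E$ with $c\in\mathbb Q_{\ge0}$, so the trivial valuation is included. We write $A_X(v)$ for its log discrepancy.
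- An *slc Fano model* over a discrete valuation ring $R$ is a flat projective $R$-scheme $\mathcal X$ such that the generic fibre is Fano, the geometric special fibre is semi-log canonical, and $-K_{\mathcal X/R}$ is $\mathbb Q$-Cartier and ample. Semi-log canonical schemes are by definition reduced and $S_2$.

## 1.4 Statements of results

**Theorem A** (Theorem 5.1). *Over every algebraically closed field of characteristic $p$ there is a Fano variety $X$ with the following properties.*

1. *$X$ is K-semistable but not K-polystable.*
2. *Every nontrivial test configuration for $X$ with normal central fibre has positive Donaldson–Futaki invariant.*
3. *The group $\operatorname{Aut}(X)^0_{\rm red}$ is unipotent and nontrivial.*

**Theorem B** (Theorem 6.1). *Let $R$ be $\overline{\mathbb F}_p[[t]]$ or the ring of integers of $W(\overline{\mathbb F}_p)[1/p](\sqrt{\zeta_p-1})$. There is a K-stable Fano variety over the fraction field of $R$ which has no slc Fano model over any discrete valuation ring dominating $R$. In the second case it can be defined over a number field.*

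**Theorem C** (Corollary 5.4 and Theorem B). *For every prime $p$ the following hold, each for suitable $n$ and $V$.*

1. *Over $\overline{\mathbb F}_p$, the stack $\mathfrak M_{n,V}$ is not an algebraic stack of finite type with an adequate moduli space.*
2. *Over $\overline{\mathbb F}_p$ and over $\mathbb Z_{(p)}$, the stack $\mathfrak M_{n,V}$ fails the existence part of the valuative criterion of properness.*

Adequate moduli spaces [2] are the generalisation of good moduli spaces appropriate to positive characteristic. Our examples have no boundary divisor. They are singular, and their dimension is $O(p^4)$.

# 2. Preliminaries

## 2.1 Weights of differential forms

We use weight functions in the manner of Mustață and Nicaise [18]. Let $L/k$ be a finitely generated field. For a nonzero $m$-canonical form $\omega$ of $L$ and a divisorial valuation $w=c\operatorname{ord}_E$, put
$$\operatorname{wt}_w(\omega)=c\,(m+\operatorname{ord}_E\omega).$$
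Here $m=1$ is allowed. We have $\operatorname{wt}_w(a\omega)=w(a)+\operatorname{wt}_w(\omega)$ for $a\in L^\times$. If $L=k(X)$ and $s$ is a nonzero section of $-mK_X$, then
$$\operatorname{wt}_w(s^{-1})=mA_X(w)-w(s). \tag{2.1}$$
The same holds for pairs. The restriction of a divisorial valuation to a subfield is divisorial, by Abhyankar's inequality.

**Lemma 2.1.** *Let $L/L'$ be a finite Galois extension and $\omega$ a top form of $L'$. Let $w$ be a divisorial valuation of $L$ with restriction $w'$.*

1. *If $[L:L']$ is invertible in $k$, then $\operatorname{wt}_{w'}(\omega)=\operatorname{wt}_w(\omega)$.*
2. *If the Galois group is $G$ and $w(x),w(\sigma x)\ge0$, then $\operatorname{wt}_{w'}(\omega)\ge\operatorname{wt}_w(\omega)-(p-1)\,w(\sigma x-x)$.*

*Proof.* The first part is the tame Hurwitz formula. In the second part the two weights are equal unless $w$ is nontrivial and $G$-invariant. In that case the ramification index or the residue degree is $p$, so $\mathcal O_w=\mathcal O_{w'}[\gamma]$ for some $\gamma$. The difference of the weights is at most the value of the different, which is $(p-1)w(\sigma\gamma-\gamma)$. Finally, $\sigma\gamma-\gamma$ divides $\sigma x-x$. ∎

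A valuation $w$ of $L'(z)$ is *monomial in $z$* if $w(\sum a_jz^j)=\min_j w(a_jz^j)$ whenever $a_j\in L'$.

**Lemma 2.2.** *Let $w$ be a divisorial valuation of $L'(z)$ with restriction $w'$ to $L'$. For a top form $\omega'$ of $L'$, put*
$$r(w)=\operatorname{wt}_w(\omega'\wedge dz)-\operatorname{wt}_{w'}(\omega').$$
*If $a\in L'[z]$ has degree $l$ and leading coefficient $a_l$, then*
$$w(a)\le w'(a_l)+l\,r(w).$$
*In particular $r(w)\ge w(z)$. Equality holds here if $w$ is monomial in $z$.*

*Proof.* The last assertion is the usual formula for the log discrepancy of a monomial valuation. For the inequality we may assume that $a$ is monic and $l>0$.

If $w'$ is trivial, then $w=c\operatorname{ord}_P$ for a closed point $P\in\mathbb P^1_{L'}$. We have $r(w)=c$ if $P\neq\infty$ and $r(w)=-c$ if $P=\infty$, and the claim follows.

Otherwise rescale $z$ by an element of $L'$ so that $w(z)\ge0$ and $a\in\mathcal O_{w'}[z]$. Let $H$ be the closed fibre of the regular surface $U=\operatorname{Spec}\mathcal O_{w'}[z]$ and let $\Delta=\frac1l\operatorname{div}(a)$. Then $r(w)=A_{U,H}(w)$, so we must show that $(U,H+\Delta)$ is log canonical along $H$.

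This follows from the bound $(\Delta\cdot H)_P\le1$ at each closed point $P\in H$. Indeed, blowing up $P$ gives the crepant boundary $H'+\mu E+\Delta'$, where $\mu=\operatorname{mult}_P\Delta\le1$. At $H'\cap E$ we have $((\mu E+\Delta')\cdot H')\le1$. At the other points of $E$ the boundary is at most $E+\Delta'$, and $(\Delta'\cdot E)\le1$. We conclude by induction on the number of blowups needed to extract $w$. ∎

## 2.2 Vertical valuations

Let $R$ be a complete discrete valuation ring with residue field $k$, fraction field $K$ and uniformiser $\pi$. Let $L/K$ be finitely generated. We call a valuation $v$ of $L$ *vertical* if $\mathcal O_v$ is the local ring of a smooth $R$-scheme at a generic point of its special fibre. We normalise it by $v(\pi)=1$.

For $a\in L^\times$, let $\bar a\in k(v)$ be the residue of $\pi^{-v(a)}a$. Similarly, a nonzero top form $\omega$ of $L/K$ becomes a generator of $\det\Omega_{\mathcal O_v/R}$ after multiplication by a power of $\pi$. Its residue is a top form $\bar\omega$ of $k(v)/k$. These operations are multiplicative.

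The restriction $v'$ of $v$ to an intermediate field $L'$ is again vertical. Indeed, Abhyankar's inequality shows that $k(v')/k$ and $L'/K$ have the same transcendence degree. Hence $\mathcal O_{v'}$ is a localisation of the normalisation in $L'$ of a polynomial ring over $R$. It is essentially smooth over $R$ because $\pi$ is a uniformiser and $k$ is perfect.

**Lemma 2.3.** *Let $U$ be a smooth integral affine curve over $\mathcal O_{v'}$ with function field $L$. Suppose that $v$ is centred at a closed point $P$ of the special fibre of $U$. Then $k(v)$ has a divisorial valuation $w$ with the following properties.*

1. *If $\omega'$ is a nonzero top form of $L'$ and $\vartheta$ generates $\Omega_{U/\mathcal O_{v'}}$, then $\operatorname{wt}_w(\overline{\omega'\wedge\vartheta})=-1$.*
2. *Let $0\ne a\in\mathcal O(U)[1/\pi]$. Write $a=\pi^ca_0$ with $a_0\in\mathcal O_{U,P}$ not divisible by $\pi$, and let $e(a)$ be the order of $a_0$ in $\mathcal O_{U,P}/\pi$. Then $-e(a)\le w(\bar a)\le0$.*

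*Moreover, $e(a)$ is at most the degree of the zero scheme of $a$ on $U_{L'}$.*

*Proof.* Let $O_0=\mathcal O_{U,P}\subset O_1\subset\cdots$ be the quadratic transforms along $v$. By [1], the valuation $v$ is the order valuation of some $O_r$.

Suppose inductively that the maximal ideal of $O_i$ is $(\pi,g_i)$, with residue field $\kappa_i$. Since $v(\pi)=1$, the ring $O_i'=O_i[g_i/\pi]$ lies in $\mathcal O_v$. We have $O_i'/\pi=\kappa_i[\tau]$. For $i<r$ the ring $O_{i+1}$ is a localisation of $O_i'$, so $\pi$ is again a regular parameter. Thus $k(v)=\kappa_r(\tau)$, and we take $w$ to be the order of vanishing at $\tau=\infty$.

The ring $O_r'$ is essentially smooth over $R$, and $\omega'\wedge\vartheta$ generates its module of top forms away from the principal prime divisor $\pi=0$. The residue therefore generates the top forms of $\kappa_r[\tau]$. It has a double pole at infinity, which proves (1).

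Let $e\le e(a)$ be the order of $a_0$ in $O_0$. Then $a_0/\pi^e$ reduces to a nonzero polynomial of degree at most $e$ in $\kappa_0[\tau]$. Its order in $O_1/\pi$ is thus at most $e$. By induction, $\bar a\in\kappa_r[\tau]$ has degree at most $e(a)$, which proves (2).

The last claim holds because the completion of $O_0/(a_0)$ is free of rank at least $e(a)$ over the completion of $\mathcal O_{v'}$. ∎

## 2.3 Cones

Let $B$ be a finitely generated normal graded domain over a field, such that $\mathbb G_m$ acts freely on $\operatorname{Spec}B$ in codimension one. Suppose that the canonical module of $B$ is generated by a form $\omega$ of degree $\iota>0$. Put $Z=\operatorname{Proj}B$ and choose $T\in\operatorname{Frac}B$ of degree one. Then $-K_Z$ is ample, and $B_{m\iota}$ is identified with $H^0(Z,-mK_Z)$ by the map $s\mapsto s_Z$ determined by
$$\omega^{m}/s=s_Z^{-1}\otimes(d\log T)^{m}. \tag{2.2}$$

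A divisorial valuation $v$ on $Z$ has a unique extension $\hat v$ which is monomial in $T$ and centred on $\operatorname{Spec}B$ away from the vertex. By (2.1), (2.2) and Lemma 2.2,
$$v(s_Z)=\hat v(s),\qquad A_Z(v)=\operatorname{wt}_{\hat v}(\omega). \tag{2.3}$$

# 3. A review of K-stability

Let $X$ be a Fano variety of dimension $n$ and volume $V$. Test configurations for $(X,-K_X)$ are taken to be normal and ample. We say that $X$ is *K-semistable* if their Donaldson–Futaki invariants $\operatorname{DF}$ are all nonnegative. It is *K-polystable*, respectively *K-stable*, if in addition $\operatorname{DF}$ vanishes only on product, respectively trivial, configurations.

For a divisorial valuation $v$, let $S(v)$ be the limit as $m\to\infty$ of the average of $v(s)/m$ over a basis of $H^0(X,-mK_X)$ compatible with $v$. Put $\beta(v)=A_X(v)-S(v)$. We need only the easy half of the valuative criterion of Fujita and Li [9, 13], which is independent of the characteristic.

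Write the central fibre of a test configuration $(\mathcal X,\mathcal L)$ as $\sum b_EE$, and let $v_E$ be the restriction of $b_E^{-1}\operatorname{ord}_E$ to $k(X)$.

**Lemma 3.1.** *There are positive numbers $m_E$ with sum $1$ such that*
$$\operatorname{DF}(\mathcal X,\mathcal L)\ge\sum_E m_E\,\beta(v_E).$$
*Some $v_E$ is nontrivial unless $\mathcal X$ is trivial. If the central fibre is integral, then equality holds, and the central fibre is the $\operatorname{Proj}$ of the associated graded ring of $\bigoplus_m H^0(X,-mK_X)$ with respect to $v_E$.*

*Proof.* Let $b_E\varphi_E$ be the coefficient of $E$ in the difference between $\mathcal L$ and the pullback of $-K_X$. Compactify over $\mathbb P^1$ and put $\mathcal E=\bar{\mathcal L}^{n+1}/((n+1)V)$. The following facts are proved in arbitrary characteristic in [6, Sections 2–5].

- We have $\operatorname{DF}=V^{-1}(K_{\bar{\mathcal X}/\mathbb P^1}+\bar{\mathcal L})\cdot\bar{\mathcal L}^n-\mathcal E$.
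- The $v_E$ are divisorial, and $A_{X\times\mathbb A^1}(E)=b_E(A_X(v_E)+1)$. They are all trivial only if $\mathcal X$ is trivial.
- The configuration is the $\operatorname{Proj}$ of the Rees algebra of the filtration $F^\lambda H^0(-mK_X)=\{s: v_E(s)+m\varphi_E\ge\lambda\text{ for all }E\}$. The asymptotic mean weight of this filtration is $\mathcal E$.

The coefficient of $E$ in $K_{\bar{\mathcal X}/\mathbb P^1}+\bar{\mathcal L}$ is therefore $b_E(A_X(v_E)+\varphi_E)+b_E-1$. We also have $\mathcal E\le S(v_E)+\varphi_E$, with equality if $E$ is the only component. Take $m_E=b_E(E\cdot\bar{\mathcal L}^n)/V$. ∎

# 4. Wild quotients of weighted hypersurfaces

## 4.1 The construction

Fix the integers
$$q=2p,\quad M=3q(2p+1),\quad C=2p(M+1),\quad b=8C+1,\quad D=pb+1,\quad N=D-2q.$$
Let $n_1,\dots,n_N$ consist of $D-p$ twice, $D+p$ twice, and $N-4$ copies of $D$. The integers $b$ and $n_j$ are prime to $p$. Put
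$$\theta=1-\sum_j\frac1{n_j},\qquad \varepsilon=\frac{2q}{D}-\theta=\frac{4p^2}{D(D^2-p^2)}.$$
Since $D>4qC\ge48p^2$, we have
$$0<\varepsilon(D+p)^2\le\tfrac14,\qquad 0<\theta C\le\tfrac12. \tag{4.1}$$

Let $R$ be a field or a discrete valuation ring in which all primes other than $p$ are invertible. Choose $\zeta,t\in R$ with $1+\zeta+\dots+\zeta^{p-1}=0$ and $t\ne0$. In characteristic $p$ this means $\zeta=1$. Put $t_0=t$ and $t_1=\dots=t_{q-1}=1$. Let $G$ act on the variables $x_j,y_j$, for $0\le j<q$, by
$$\sigma x_j=\zeta x_j+t_jy_j,\qquad\sigma y_j=y_j,$$
and trivially on further variables $u_1,\dots,u_N$. Define
$$\eta_j=\sigma x_j-x_j,\qquad \nu_j=\prod_{g\in G}gx_j.$$
Then $\sigma\eta_j=\zeta\eta_j$ and $R[x_j,y_j]^G=R[\nu_j,y_j]$. The roots of $\nu_j(\,\cdot\,,y_j)-\nu_j(x_j,y_j)$ are the $gx_j$, so
$$\partial\nu_j/\partial x_j=(\text{nonzero constant})\cdot\eta_j^{p-1}. \tag{4.2}$$

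We consider invariant forms of degree $D$ of the shape
$$f=\sum_{j=0}^{q-1}y_j\,g_j(\nu_0,\dots,\nu_{q-1},y_0^p,\dots,y_{q-1}^p), \tag{4.3}$$
where the $g_j$ are forms of degree $b$. We always assume that the origin is the only critical point of $f$ over the algebraic closure of $\operatorname{Frac}R$. This is a nonempty open condition. Indeed, by (4.2) the binary forms $y_j(\nu_j^b+cy_j^{pb})$ have distinct roots for general $c$, and their sum satisfies the condition.

Let $d=\operatorname{lcm}(D-p,D,D+p)$. Give $x_j$ and $y_j$ the weight $d/D$, and give $u_j$ the weight $d/n_j$. Set
$$F=f+\sum_ju_j^{n_j},\qquad \widetilde B=R[x,y,u]/(F),\qquad B=\widetilde B^G,\qquad Q=R[x,y]^G.$$
Then $B=Q[u]/(F)$. The form $\omega_Q=\bigwedge_j dx_j\wedge dy_j$ is invariant because $p$ divides $q$. So is
$$\omega=\omega_Q\wedge\frac{du_2\wedge\dots\wedge du_N}{u_1^{n_1-1}},$$
which has degree $\iota=\varepsilon d>0$. Up to a constant, $\omega$ does not depend on the numbering of the $u_j$.

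## 4.2 K-stability of the quotient

Suppose that $R$ is an algebraically closed field. Put $Y=\operatorname{Proj}\widetilde B$ and $Z=\operatorname{Proj}B=Y/G$. The punctured cone $\widehat Y=\operatorname{Spec}\widetilde B\smallsetminus\{0\}$ is smooth, and $\omega$ trivialises its canonical bundle.

The group $G$ acts freely on $\widehat Y$ outside the common zeros of the $\eta_j$. The three weights of the $u_j$ have no common factor and each occurs at least twice, so $\mathbb G_m$ acts freely in codimension one on both cones. Hence Section 2.3 applies to $\widetilde B$ and $B$, and $Y\to Z$ is étale in codimension one.

The first estimate below is of the kind used by Johnson and Kollár [10].

**Lemma 4.1.** *Let $w$ be a divisorial valuation centred on $\widehat Y$, and let $0\ne s\in\widetilde B_{m\iota}$. Then*
$$w(s)\le\tfrac m4A_{\widehat Y}(w),\qquad (p-1)\min_jw(\eta_j)\le\tfrac12A_{\widehat Y}(w).$$

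*Proof.* As ordinary polynomials, $F$ has degree $D+p$ and $s$ has degree at most $m\varepsilon(D+p)$. By Bézout's theorem and (4.1), the divisor of $s$ has multiplicity at most $m/4$ at every point of $\widehat Y$. An effective $\mathbb Q$-divisor of multiplicity at most one on a smooth variety is log canonical, which gives the first inequality.

For the second we may assume that all the $\eta_j$ vanish at the centre of $w$. They are $q$ independent linear forms and $\widehat Y$ is a smooth hypersurface, so $q-1$ of them are part of a local coordinate system. Hence $A_{\widehat Y}(w)\ge(2p-1)\min_j w(\eta_j)$. ∎

**Proposition 4.2.** *The variety $Z$ is a K-stable Fano variety.*

*Proof.* Let $v$ be a nontrivial divisorial valuation on $Z$, and extend $\hat v$ to a valuation $w$ of $\operatorname{Frac}\widetilde B$. By (2.3) and Lemmas 2.1 and 4.1,
$$A_Z(v)\ge\tfrac12A_{\widehat Y}(w)>0,\qquad S(v)\le\tfrac14A_{\widehat Y}(w).$$
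Thus $Z$ is klt and $\beta(v)>0$. Now apply Lemma 3.1. ∎

# 5. A K-semistable Fano variety with no polystable degeneration

Let $k$ have characteristic $p$, and take $R=k$ and $\zeta=t=1$ in Section 4. Let $G$ act on the coordinate of $\mathbb P^1$ by $\sigma z=z+1$, and put
$$X=(Y\times\mathbb P^1)/G.$$
Away from the fixed points of $G$ on $Y$, this is the $\mathbb P^1$-bundle over $Z$ attached to an extension of $\mathcal O$ by $\mathcal O$. Let $\Sigma\subset X$ be the divisor $z=\infty$.

**Theorem 5.1.** *The variety $X$ is Fano and has the three properties in Theorem A.*

## 5.1 The valuative computation

The quotient map is étale in codimension one. Thus $H^0(X,-mK_X)$ is the space of invariant polynomials $s\in\widetilde B_{m\iota}[z]$ of degree $l(s)\le2m$ in $z$. Let $J_{m,l}\subset B_{m\iota}$ be the space of coefficients of $z^l$ in the sections with $l(s)\le l$.

**Lemma 5.2.** *The average of $l(s)/m$, over a basis compatible with the filtration by $l(s)$, tends to $1$.*

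*Proof.* Write $l=pi+j$ with $0\le j<p$. The polynomial $(z^p-z)^i(y_1z-x_1)^j$ is invariant, so
$$y_1^jB_{m\iota-jd/D}\subset J_{m,l}\subset B_{m\iota}\qquad(0\le l\le2m). \tag{5.1}$$
The ring $B$ is a finitely generated domain which is nonzero in all large degrees. Hence $\dim B_{e-c}/\dim B_e\to1$ for fixed $c$, and $l(s)/m$ becomes uniformly distributed on $[0,2]$. ∎

The next argument is a variant for quotients of the one in Zhuang's product theorem [25].

**Proposition 5.3.** *Let $v$ be a nontrivial divisorial valuation on $X$. Then $A_X(v)>0$ and $\beta(v)\ge0$. Moreover, $\beta(v)=0$ if and only if $v$ is a multiple of $\operatorname{ord}_\Sigma$.*

*Proof.* Choose $T\in\operatorname{Frac}B$ of degree one. Extend $v$ to $k(Y)(z)$, and then monomially in $T$ to a valuation $w$ of $(\operatorname{Frac}\widetilde B)(z)$. We choose $w(T)$ so that the restriction $w'$ of $w$ to $\operatorname{Frac}\widetilde B$ is centred on $\widehat Y$. Put $a=A_{\widehat Y}(w')$ and $r=r(w)$, so that $\operatorname{wt}_w(\omega\wedge dz)=a+r$.

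By Lemmas 2.1 and 4.1, the weight of $\omega\wedge dz$ at the restriction of $w$ to $k(X)(T)$ is at least $a/2+r$. By Lemmas 2.2 and 4.1, a section $s$, viewed as a polynomial, satisfies $w(s)\le ma/4+l(s)r$. Equations (2.1) and (2.2) now give
$$A_X(v)-\frac{v(s)}m\ \ge\ \frac a4+\Big(1-\frac{l(s)}m\Big)r. \tag{5.2}$$
Taking sections with $l(s)=0$ and $l(s)=2m$ shows that $A_X(v)\ge a/4+|r|$. This is positive, since $a=0$ forces $w'$ to be trivial and then $r\neq0$.

Average (5.2) over a basis compatible with both $v$ and $l$. By Lemma 5.2 we obtain $\beta(v)\ge a/4$.

It remains to treat the case $a=0$. After rescaling, $v$ is then induced by a prime divisor $\Gamma\subset Y\times\mathbb P^1$, and $A_X(v)=1$. There are three possibilities.

- If $\Gamma$ dominates $\mathbb P^1$, restrict $s$ to a general slice $z=c$. Lemma 4.1 gives $v(s)\le m/4$, so $\beta(v)\ge3/4$.
- If $\Gamma$ is the slice $z=c$ with $c\in k$, then $s$ vanishes to the same order along the $p$ slices $z\in c+\mathbb F_p$. Hence $v(s)\le l(s)/p$ and $\beta(v)\ge1-1/p$.
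- If $\Gamma$ is the slice $z=\infty$, then $v(s)=2m-l(s)$ and $\beta(v)=0$. ∎

## 5.2 The degeneration and the moduli stack

*Proof of Theorem 5.1.* By Proposition 5.3 and Lemma 3.1, $X$ is a K-semistable Fano variety. They also show that a nontrivial test configuration with integral central fibre and $\operatorname{DF}=0$ has central fibre
$$X_0=\operatorname{Proj}\bigoplus_m\bigoplus_{l=0}^{2m}J_{m,l}\,z^l.$$

We claim that $X_0$ is not normal. The ring above is a subring of the anticanonical ring of $Z\times\mathbb P^1$. By (5.1) it contains all $p$-th powers, and the induced finite morphism $Z\times\mathbb P^1\to X_0$ is birational. If $X_0$ were normal, we would have $J_{m,1}=B_{m\iota}$ for large $m$. However, if $a_1z+a_0$ is invariant, then
$$a_1=a_0-\sigma a_0\in(y_0,\dots,y_{q-1}).$$
Thus $J_{m,1}$ has base points on $Y$, while $B_{m\iota}$ has none. This proves the claim, and with it property (2).

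Next let $G$ act on $Y\times\mathbb P^1\times\mathbb A^1_\tau$ with $\sigma z=z+\tau$, and let $\mathbb G_m$ scale $z$ and $\tau$. The quotient by $G$ is a normal test configuration for $X$ with integral central fibre, and its valuation is $\operatorname{ord}_\Sigma$. It has $\operatorname{DF}=0$, and it is not a product because $X_0$ is not normal. This proves (1).

A nontrivial action of $\mathbb G_m$ on $X$ and its inverse would give product configurations with opposite Donaldson–Futaki invariants, contradicting (2). Hence $\operatorname{Aut}(X)^0_{\rm red}$ is unipotent. It is nontrivial because the translations of $z$ commute with $G$. This proves (3). ∎

**Corollary 5.4.** *Let $n$ and $V$ be the dimension and volume of $X$. If $\mathfrak M_{n,V}$ is an algebraic stack of finite type over $k$, then it has no adequate moduli space.*

*Proof.* Passing to the frame bundle of $H^0(-mK)$, write $\mathfrak M_{n,V}=[W/\mathrm{GL}_h]$ with $W$ an algebraic space. Suppose that an adequate moduli space exists, and pull back to an affine étale neighbourhood of the image of $X$. An adequately affine algebraic space is affine [2, Theorem 4.3.1], so we may assume that $W$ is affine.

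By the Hilbert–Mumford criterion [11, Theorem 1.4], a one parameter subgroup degenerates a point representing $X$ into a closed orbit. This gives a test configuration whose central fibre is a K-semistable Fano variety. Its Donaldson–Futaki invariant equals that of the induced product configuration of the central fibre, and so vanishes.

By property (2) the configuration is trivial, so the closed orbit also represents $X$. An affine orbit of a reductive group has reductive reduced stabilisers [20]. This contradicts property (3). ∎

# 6. A K-stable Fano variety with no reduction

Let $R$ be a complete discrete valuation ring with maximal ideal $\mathfrak m=(\pi)$, fraction field $K$ and residue field $k$ of characteristic $p$. In the construction of Section 4 we now assume that
$$t\in\mathfrak m,\qquad \zeta-1\in t\mathfrak m. \tag{6.1}$$
For the two rings in Theorem B we take $\zeta=1$, respectively $\zeta=\zeta_p$ and $t=\sqrt{\zeta_p-1}$.

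Choose the forms $g_j$ in (4.3) so that their reductions satisfy Lemma A.1. The lifts of a given reduction are Zariski dense, so this is compatible with our assumption on the critical points of $f$. For the second ring in Theorem B we may take the coefficients to be algebraic numbers. The construction and the hypotheses are preserved by extensions of $R$.

Put $\mathcal Z=\operatorname{Proj}B$. Its generic fibre $Z$ is a K-stable Fano variety by Proposition 4.2.

**Theorem 6.1.** *The variety $Z$ has no slc Fano model over any discrete valuation ring dominating $R$.*

We first show that $\mathcal Z$ is not such a model. We then exclude every other vertical valuation, first on the linear quotient $\operatorname{Spec}Q$ and then on the hypersurface.

## 6.1 The natural limit

The reduction of $F$ is irreducible by Eisenstein's criterion in $u_1$. Therefore $B/\pi\subset\widetilde B/\pi$ is a domain, and $\mathcal Z$ is a normal scheme with integral special fibre $\mathcal Z_0$.

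**Lemma 6.2.** *The scheme $\mathcal Z_0$ is not $S_2$.*

*Proof.* Let $I=(\eta_0,\dots,\eta_{q-1})\subset\widetilde B$. Outside $V(I)$ the action is free, and taking invariants commutes with base change. The finite morphism $\operatorname{Proj}(\widetilde B/\pi)^G\to\mathcal Z_0$ is thus an isomorphism in codimension one. If $\mathcal Z_0$ were $S_2$, this morphism would be an isomorphism, and every invariant of $\widetilde B/\pi$ of large and divisible degree would lift to $B$.

The variable $x_0$ is invariant modulo $\pi$. Choose a monomial $g$ in the $u_j$ so that $x_0g$ has such a degree, and suppose that $x_0g+\pi h$ is invariant. Then
$$\eta_0g=-\pi(\sigma h-h)\in\pi I.$$
The ring $\widetilde B/(\eta_1,\dots,\eta_{q-1})$ is obtained by eliminating $y_1,\dots,y_{q-1}$. It is a domain in which $\eta_0\ne0$ and $g\notin(\pi)$. Cancelling $\eta_0$ in this ring gives a contradiction. ∎

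## 6.2 Valuations on the linear quotient

**Proposition 6.3.** *Let $v$ be a vertical valuation of $\operatorname{Frac}Q$ with $\min_j\{v(\nu_j),v(y_j)\}=0$. Suppose that $v$ is not the valuation of the prime ideal $\pi Q$. Then $k(v)$ has a divisorial valuation $w$ such that*
$$\operatorname{wt}_w(\bar\omega_Q)\le-1,\qquad w(\bar f)\ge-C,\qquad w(\bar a)\ge-2e$$
*for every nonzero $a\in Q\otimes K$ of ordinary degree $e$.*

*Proof.* *Step 1: a smooth chart.* Extend $v$ to $K(x,y)$. It is nonnegative on $R[x,y]$, which is integral over $R[\nu,y]$. Choose $i$ with $v(\eta_i)$ minimal, taking $i\ne0$ if possible. For $j\ne i$ the functions
$$\rho_j=\eta_j/\eta_i,\qquad \xi_j=x_j-\rho_jx_i$$
are invariant. Together with $y_i$ and $\nu_i$ they generate $\operatorname{Frac}Q$.

If $i=0$, let $z=(z_1,\dots,z_{2q})$ be the list of these generators. If $i\ne0$, choose $\gamma\in R$ with $v(\gamma)=\min\{v(y_i),v(t)\}$. By (6.1) this number also equals $\min\{v(\eta_i),v(t)\}$. Let $z$ be the same list, with $y_i$ and $\rho_0$ replaced by
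$$y'=y_i/\gamma,\qquad\rho'=\gamma\rho_0/t.$$
All entries of $z$ lie in $\mathcal O_v$. For $\rho'$ this is clear if $v(\gamma)=v(t)$, and otherwise it follows from $\rho'=(\eta_0/t)(\gamma/\eta_i)$.

Put $c_j=(\zeta-1)/t_j\in\mathfrak m$. For $j\ne i$ we have
$$x_j=\xi_j+\rho_jx_i,\qquad y_j+c_jx_j=\rho_j\eta_i/t_j. \tag{6.2}$$
When $i\neq0$ we also have $c_i/\gamma\in\mathfrak m$ and
$$\eta_i=\gamma\big(y'+(c_i/\gamma)x_i\big),\qquad \rho_0\eta_i/t=\rho'\big(y'+(c_i/\gamma)x_i\big). \tag{6.3}$$
Hence every $x_j$ and $y_j$ is a polynomial over $R$ of degree at most $2$ in $z$ and $x_i$.

The definition of $\nu_i$ gives a monic equation of degree $p$ for $x_i$ over $R[z]$. Reduction modulo this equation does not raise total degrees, and it takes an invariant into $R[z]$. Therefore $Q\subset R[z]$, and an invariant of degree $e$ has degree at most $2e$ in $z$. By (4.2) and (6.2),
$$\omega_Q=(\text{nonzero constant})\cdot\eta_i^{\,p}\,dz_1\wedge\dots\wedge dz_{2q}, \tag{6.4}$$
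since $(q-1)-(p-1)=p$. Note that $\eta_i^p\in Q$.

*Step 2: the reduction of $f$.* Let $\Phi$ be the list of the reductions of the $\nu_j$ and $y_j^p$ in $k[z]$. Its entries have degree at most $2p$. They are not all proportional, since $\nu_i$ is a coordinate and, for $j\ne i$, the reduction of $\nu_j$ is monic of degree $p$ in $\xi_j$.

Divide the $y_j\in R[z]$ by the largest power of $\pi$ which divides them all, and let $\ell_j\in k[z]$ be the reductions. After the same division, $f$ reduces to
$$f_0=\sum_j\ell_j\,g_j(\Phi).$$
By Lemma A.1, if $\Phi(P_0)\neq0$, then $f_0$ vanishes to order at most $C$ at $P_0$ along a general line through $P_0$. In particular $f_0\ne0$.

Let $\Gamma\subset\operatorname{Spec}k[z]$ be the closure of the centre of $v$. By hypothesis $\Phi$ does not vanish identically on $\Gamma$.

*Step 3: $\Gamma$ is a proper subvariety.* Choose a closed point $P_0\in\Gamma$ with $\Phi(P_0)\ne0$, and a general line through it. After a linear change of coordinates over $R$, this line has direction $z_1$. It is not contained in $\Gamma$, so the projection forgetting $z_1$ is generically finite on $\Gamma$.

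Let $v'$ be the restriction of $v$ to $K(z_2,\dots,z_{2q})$. Then $v$ is centred at a closed point of the special fibre of $U=\operatorname{Spec}\mathcal O_{v'}[z_1]$. Some Hasse derivative of $f_0$ with respect to $z_1$, of order at most $C$, is nonzero at $P_0$, and hence at the generic point of $\Gamma$. Thus $e(f)\le C$. Lemma 2.3, together with (6.4) and the degree bound of Step 1, gives the three inequalities.

*Step 4: $\Gamma$ is the whole space.* Now $v$ is the valuation of $\pi R[z]$, and $k(v)=k(z)$. We have $i\ne0$, since otherwise the $\rho_j$ would vanish on $\Gamma$. If $\gamma$ were a unit, (6.2) and (6.3) would show that the reductions of the $x_j$ and $y_j$ are algebraically independent. Then $v$ would be the valuation of $\pi Q$. Hence $\gamma\in\mathfrak m$.

Let $w$ be the monomial valuation of $k(z)$ with $w(y')=-1$, $w(\rho')=1$ and all other weights zero. The third inequality follows from the degree bound. By (6.3) and (6.4), the form $\bar\omega_Q$ is a constant multiple of $y'^p\,dz_1\wedge\dots\wedge dz_{2q}$, which has weight $-p$.

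Modulo $\pi$ we have
$$y_0\equiv\rho'y',\qquad y_j\equiv0\quad(j\ne0),\qquad \nu_j\equiv\xi_j^p+\rho_j^p\nu_i\quad(j\ne i),$$
where $\rho_0=(t/\gamma)\rho'$. So $w$ is nonnegative on the entries of $\Phi$. Since $\bar f=f_0$ and the $\ell_j$ have degree at most $2$, we get $w(\bar f)\ge-2$. ∎

## 6.3 Valuations on the hypersurface

**Proposition 6.4.** *Let $v$ be a vertical valuation of $\operatorname{Frac}B$ such that $\min_j\{v(\nu_j),v(y_j)\}=0$ and $d$ divides every $v(u_j)$. Suppose that $v$ is not the valuation of $\pi B$. Then $k(v)$ has a divisorial valuation $w$ such that*
$$m\operatorname{wt}_w(\bar\omega)<w(\bar s)\qquad\text{for all }m\text{ and all }0\ne s\in B_{m\iota}\otimes K.$$

*Proof.* Let $\lambda=\min_jn_jv(u_j)$, and renumber the $u_j$ so that the minimum is attained at $j=1$. The elements $u_j'=\pi^{-\lambda/n_j}u_j$ lie in $\mathcal O_v$, the element $u_1'$ is a unit, and
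$$\sum_ju_j'^{\,n_j}+\pi^{-\lambda}f=0. \tag{6.5}$$
In particular $v(f)\ge\lambda$. Let $v_Q$ be the restriction of $v$ to $\operatorname{Frac}Q$.

*Case 1: the images of $u_2',\dots,u_N'$ in $k(v)$ are algebraically dependent over $k(v_Q)$.* We may assume that the image of $u_2'$ is algebraic over $k(v')$, where $v'$ is the restriction of $v$ to $L'=(\operatorname{Frac}Q)(u_3,\dots,u_N)$. Equation (6.5) and the condition $u_1'\ne0$ define a smooth curve $U$ over $\mathcal O_{v'}$, with coordinates $u_1'$ and $u_2'$. The valuation $v$ is centred at a closed point of its special fibre.

Lemma 2.3 gives $w$ with $\operatorname{wt}_w(\bar\omega)=-1$. The norm of $s$ to $L'[u_2]$ has degree at most $n_1n_2m\varepsilon\le m/4$. This bounds the degree of the zero scheme of $s$ on $U_{L'}$, so $w(\bar s)\ge-m/4>-m$.

*Case 2: these images are algebraically independent.* Let $\varphi\in k(v_Q)$ be the image of $\pi^{-\lambda}f$, which is either $0$ or $\bar f$. The equation
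$$\bar u_1^{n_1}+\sum_{j\ge2}\bar u_j^{n_j}+\varphi=0$$
is irreducible over $k(v_Q)(\bar u_2,\dots,\bar u_N)$. By comparing degrees, $k(v)$ is the cyclic extension which it defines. Also
$$\bar\omega=\bar\omega_Q\wedge d\bar u_2\wedge\dots\wedge d\bar u_N/\bar u_1^{n_1-1}.$$
Write $s=\sum_Ja_Ju^J$ with $J_1<n_1$ and homogeneous $a_J\in Q\otimes K$. The monomials $\bar u^J$ are linearly independent over $k(v_Q)$. Hence $v(s)=\min_J v(a_Ju^J)$, and $\bar s$ is the sum of the $\bar a_J\bar u^J$ over the terms attaining the minimum.

Let $w_Q$ be a divisorial valuation of $k(v_Q)$, and let $\mu\le w_Q(\varphi)$ be rational. Extend $w_Q$ monomially by $w(\bar u_j)=\mu/n_j$ for $j\ge2$, and then extend it to $k(v)$. We find $w(\bar u_1)=\mu/n_1$. Since $n_1$ is prime to $p$, Lemmas 2.1 and 2.2 give
$$\operatorname{wt}_w(\bar\omega)=\operatorname{wt}_{w_Q}(\bar\omega_Q)-\theta\mu. \tag{6.6}$$

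Suppose first that $v_Q$ is not the valuation of $\pi Q$. Take $w_Q$ from Proposition 6.3, and put $\mu=\min\{0,w_Q(\varphi)\}\ge-C$. Then (4.1) and (6.6) give $\operatorname{wt}_w(\bar\omega)\le-1/2$. If $a_J$ has ordinary degree $e_J$, then $e_J/D+\sum_jJ_j/n_j=m\varepsilon$. Therefore
$$w(\bar a_J\bar u^J)\ge-2e_J-C\sum_j\frac{J_j}{n_j}\ge-2Dm\varepsilon\ge-\frac m4,$$
and so $w(\bar s)\ge-m/4>-m/2$.

Suppose finally that $v_Q$ is the valuation of $\pi Q$. Then $v(f)=0$, because the reduction of $f$ is nonzero by Lemma A.1. Hence $\lambda\le0$. If $\lambda=0$, the formula for $v(s)$, which applies to every element of $B$, shows that $v$ is the valuation of $\pi B$. So $\lambda<0$ and $\varphi=0$. Take $w_Q$ trivial and $\mu=1$. Then $\operatorname{wt}_w(\bar\omega)=-\theta<0$, while $w(\bar s)\ge0$. ∎

## 6.4 Exclusion of all other limits

*Proof of Theorem 6.1.* Suppose that $\mathcal Z'$ is an slc Fano model of $Z$ over a discrete valuation ring dominating $R$. We may enlarge this ring so that it is complete with algebraically closed residue field, and rename it $R$. The special fibre of $\mathcal Z'$ is reduced. Thus $\mathcal Z'$ is normal, and each component of its special fibre defines a vertical valuation of $K(Z)$.

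Suppose that the only valuation obtained in this way is that of $\mathcal Z_0$. Then $\mathcal Z$ and $\mathcal Z'$ are isomorphic in codimension one. The ample line bundles $\mathcal O_{\mathcal Z}(m\iota)$ and $\omega_{\mathcal Z'/R}^{[-m]}$ agree on $Z$, and the special fibre is a principal prime divisor, so their section rings are isomorphic. Hence $\mathcal Z'\cong\mathcal Z$, contradicting Lemma 6.2.

So there is a component whose valuation is not that of $\mathcal Z_0$. Let $E$ be its normalisation and $\Delta$ the conductor divisor on $E$. The pair $(E,\Delta)$ is log canonical, and $\omega^{[m]}_{\mathcal Z'/R}$ pulls back to $\mathcal O(m(K_E+\Delta))$.

Extend the valuation of $E$ monomially in $T$ to a valuation $v$ of $\operatorname{Frac}B=K(Z)(T)$, choosing $v(T)$ so that $\min_j\{v(\nu_j),v(y_j)\}=0$. After a base change with sufficiently divisible ramification index, $v(T)$ is an integer and $d$ divides every $v(u_j)$. Then $v$ is vertical, with residue field $k(E)(\bar T)$. Let $w$ be the valuation given by Proposition 6.4, and let $w'$ be its restriction to $k(E)$.

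Since $-K_{\mathcal Z'/R}$ is ample, some section of $\omega_{\mathcal Z'/R}^{[-m]}$ does not vanish at the centre of $w'$. Let $s\in B_{m\iota}\otimes K$ be the corresponding element, and let $s_E$ be the restriction of the section to $E$. Taking residues in (2.2) gives
$$\bar\omega^m/\bar s=s_E^{-1}\otimes(d\log\bar T)^m.$$
By Lemma 2.2 and (2.1),
$$m\operatorname{wt}_w(\bar\omega)-w(\bar s)\ \ge\ \operatorname{wt}_{w'}(s_E^{-1})=mA_{E,\Delta}(w')\ \ge\ 0.$$
This contradicts Proposition 6.4. ∎

# 7. Further directions

## 7.1 Smooth varieties and large characteristic

The dimension of our examples grows with $p$, so they say nothing about a fixed dimension in large characteristic. We also do not know whether the varieties in Theorems A and B can be taken smooth.

## 7.2 Non-normal objects

The missing degeneration in Theorem A and the missing limit in Theorem B both exist as non-normal schemes. As Kollár suggests for stable varieties [12], one might recover a proper moduli space by admitting some fibres which are K-semistable only after normalisation. It would be interesting to determine which families should be admitted.

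# Appendix A. A dimension count

**Lemma A.1.** *There is a dense open set of tuples $(g_0,\dots,g_{q-1})$ of forms of degree $b$ in $2q$ variables over $k$ with the following property, valid over any algebraically closed extension of $k$. Let $\Phi_1,\dots,\Phi_{2q}$ and $\ell_0,\dots,\ell_{q-1}$ be polynomials of degree at most $2p$ in one variable $\tau$. Suppose that $\Phi(0)\ne0$, that the $\Phi_i$ are not all proportional, and that the $\ell_j$ are not all zero. Then*
$$\operatorname{ord}_{\tau=0}\sum_j\ell_j\,g_j(\Phi)\le C.$$

*Proof.* The pairs $(\Phi,\ell)$ form an open subset of an affine space of dimension $M$. Fix such a pair and an index $j$ with $\ell_j\ne0$. Choose linear forms $h_0$ and $h_1$ such that $h_0(\Phi)$ does not vanish at $0$, while $h_1(\Phi)$ is a nonzero polynomial which does. The polynomials
$$\ell_j\,h_0(\Phi)^{b-r}h_1(\Phi)^r,\qquad0\le r\le M,$$
have distinct orders at $0$, all at most $2p(M+1)=C$.

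Vanishing to order greater than $C$ therefore imposes at least $M+1$ independent linear conditions on $(g_0,\dots,g_{q-1})$. As $(\Phi,\ell)$ varies, the tuples satisfying these conditions lie in a proper closed subset defined over $k$. ∎

# Bibliography

[1] S. Abhyankar. On the valuations centered in a local domain. *Amer. J. Math.* 78, 1956.

[2] J. Alper. Adequate moduli spaces and geometrically reductive group schemes. *Algebr. Geom.* 1, 2014.

[3] J. Alper, H. Blum, D. Halpern-Leistner and C. Xu. Reductivity of the automorphism group of K-polystable Fano varieties. *Invent. Math.* 222, 2020.

[4] H. Blum, D. Halpern-Leistner, Y. Liu and C. Xu. On properness of K-moduli spaces and optimal degenerations of Fano varieties. *Selecta Math.* 27, 2021.

[5] H. Blum and C. Xu. Uniqueness of K-polystable degenerations of Fano varieties. *Ann. of Math.* 190, 2019.

[6] S. Boucksom, T. Hisamoto and M. Jonsson. Uniform K-stability, Duistermaat–Heckman measures and singularities of pairs. *Ann. Inst. Fourier* 67, 2017.

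[7] P. Cascini and H. Tanaka. Purely log terminal threefolds with non-normal centres in characteristic two. *Amer. J. Math.* 141, 2019.

[8] G. Ellingsrud and T. Skjelbred. Profondeur d'anneaux d'invariants en caractéristique $p$. *Compositio Math.* 41, 1980.

[9] K. Fujita. A valuative criterion for uniform K-stability of $\mathbb Q$-Fano varieties. *J. Reine Angew. Math.* 751, 2019.

[10] J. Johnson and J. Kollár. Kähler–Einstein metrics on log del Pezzo surfaces in weighted projective 3-spaces. *Ann. Inst. Fourier* 51, 2001.

[11] G. Kempf. Instability in invariant theory. *Ann. of Math.* 108, 1978.

[12] J. Kollár. Families of stable 3-folds in positive characteristic. *Épijournal Géom. Algébrique* 7, 2023.

[13] C. Li. K-semistability is equivariant volume minimization. *Duke Math. J.* 166, 2017.

[14] C. Li, X. Wang and C. Xu. Algebraicity of the metric tangent cones and equivariant K-stability. *J. Amer. Math. Soc.* 34, 2021.

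[15] C. Li and C. Xu. Special test configuration and K-stability of Fano varieties. *Ann. of Math.* 180, 2014.

[16] Y. Liu, C. Xu and Z. Zhuang. Finite generation for valuations computing stability thresholds and applications to K-stability. *Ann. of Math.* 196, 2022.

[17] Y. Liu and Z. Zhuang. On the sharpness of Tian's criterion for K-stability. arXiv:1903.04719.

[18] M. Mustață and J. Nicaise. Weight functions on non-Archimedean analytic spaces and the Kontsevich–Soibelman skeleton. *Algebr. Geom.* 2, 2015.

[19] Q. Posva. Pathological MMP singularities as $\alpha_p$-quotients. arXiv:2501.01179.

[20] R. Richardson. Affine coset spaces of reductive algebraic groups. *Bull. London Math. Soc.* 9, 1977.

[21] J. Ross and R. Thomas. An obstruction to the existence of constant scalar curvature Kähler metrics. *J. Differential Geom.* 72, 2006.

[22] B. Totaro. The failure of Kodaira vanishing for Fano varieties, and terminal singularities that are not Cohen–Macaulay. *J. Algebraic Geom.* 28, 2019.

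[23] C. Xu and Z. Zhuang. Open problems in K-stability of Fano varieties. arXiv:2601.15576.

[24] T. Yasuda. Discrepancies of $p$-cyclic quotient varieties. *J. Math. Sci. Univ. Tokyo* 26, 2019.

[25] Z. Zhuang. Product theorem for K-stability. *Adv. Math.* 371, 2020.
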